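\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathcal P}
\newcommand{\kk}{\mathbf k}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dens}{\overline{\mathrm d}}

\begin{document}

\title{Bernoulli numbers modulo primes, determinants and finite zeta values in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that for each odd $k\geq 3$ there are infinitely many primes $p$ which do not divide the Bernoulli number $B_{p-k}$. Equivalently, the finite zeta value $Z(k)$ is non-zero. We prove that $Z(k)$ is non-zero, and even irrational, for some odd $k$ in every interval $[s,s+c\sqrt{s\log s}]$ with $s$ large, and for infinitely many $k$ in every arithmetic progression of odd integers. Both statements follow from upper bounds for the density of primes satisfying a prescribed system of congruences on the $B_{p-k}$. The proofs compare the size of a determinant of confluent Vandermonde type with its corank modulo many primes.
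\end{abstract}

\maketitle

\section{Introduction}

It is easy to compute the Bernoulli numbers modulo a given prime, but very hard to say anything about them as the prime varies. We do not know if there are infinitely many regular primes. A weaker question is the following: given an odd integer $k\geq 3$, are there infinitely many primes $p$ such that $p\nmid B_{p-k}$? In this paper we show that the integers $k$ for which the answer is yes meet every sufficiently long interval and every arithmetic progression of odd integers. Here `sufficiently long' means little more than the square root of the left endpoint.

\subsection{Finite zeta values}
Consider the $\Q$-algebra $\mathcal A=\prod_p\F_p\big/\bigoplus_p\F_p$ and its elements
\[ Z(k)=\Big(\frac{B_{p-k}}{k}\bmod p\Big)_p\ ,\qquad k\geq 2\ .\]
They vanish when $k$ is even. For odd $k$ they play the part of $\zeta(k)$ in Kaneko and Zagier's theory of finite multiple zeta values \cite{Kaneko}. For example, for large $p$ one has \cite{Hoffman,Zhao}
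\begin{equation}\label{double}
\sum_{0<i<j<p}\frac{1}{i^aj^b}\equiv\pm\binom{a+b}{a}\frac{B_{p-a-b}}{a+b}\pmod p\ .
\end{equation}
The question above asks if $Z(k)\neq0$. This is predicted by the conjecture of Kaneko and Zagier, and would follow from the infinitude of regular primes (see \cite{Kaneko,Seki}). We know of no unconditional result on it in the literature.

Much more is known about real zeta values. Ball and Rivoal \cite{BR} proved that infinitely many odd zeta values are irrational, and Zudilin \cite{Zud02} found one among $\zeta(s+2),\zeta(s+4),\ldots,\zeta(8s-1)$ for every odd $s$. Later progress includes \cite{Fischler,Fauzan,FLSZ}, and a proof of their algebraic independence has just been announced \cite{OpenAI}. We are not aware of any way to transfer such statements from $\mathbb R$ to $\mathcal A$.

\subsection{Results}
Let $T$ be a finite set of integers $\geq2$ and let $r=(r_l)_{l\in T}\in\Q^T$. Denote by $\PP(T,r)$ the set of primes $p>\max T+2$, not dividing the denominators of the $r_l$, such that
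\[ B_{p-l}\equiv r_l \pmod p\qquad\hbox{for all } l\in T\ .\]
For a set of primes $\PP$ we write
\[\theta(\PP,x)=\sum_{p\in\PP,\ p\leq x}\log p\qquad\hbox{and}\qquad \dens(\PP)=\limsup_{x\to\infty}\frac{\theta(\PP,x)}{x}\ .\]
By the prime number theorem, $\dens(\PP)$ is the upper density of $\PP$ among all primes. Implied constants are absolute unless stated otherwise.

\begin{thm}\label{thm:interval}
Let $2\leq L\leq s$ be integers and let $T$ be the set of odd integers in $[s,s+L]$. For every $r\in\Q^T$,
\[\dens(\PP(T,r))\ll\frac{s\log s}{L^2}\ .\]
If $r=0$, then $\theta(\PP(T,0),x)\ll x\,s\log s/L^2$ uniformly for $x\geq 32s^3$.
\end{thm}

\begin{thm}\label{thm:AP}
Let $g\geq2$ be even, let $k_0$ be odd, and put $d=\varphi(g)$. Let $s$ be an integer which is sufficiently large in terms of $g$, and let $T$ be the set of $l\equiv k_0 \pmod g$ in $[s,s^{d+1}]$. For every $r\in\Q^T$,
\[\dens(\PP(T,r))\ll_g s^{-1/(2d^2)}\log s\ .\]
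\end{thm}

If $Z(l)\in\Q$ for all $l\in T$, and we put $r_l=lZ(l)$, then $\PP(T,r)$ contains all but finitely many primes. Hence:

\begin{cor}\label{cor:main}
There is an absolute constant $c$ such that, for all large $s$, the interval
\[ \big[\,s\ ,\ s+c\sqrt{s\log s}\,\big]\]
contains an odd $k$ with $Z(k)\notin\Q$. Every arithmetic progression of positive odd integers contains infinitely many such $k$. For each such $k$, there are infinitely many primes $p$ with $p\nmid B_{p-k}$.
\end{cor}

By \eqref{double}, all finite double zeta values of these weights are non-zero. The case $r=0$ also has a cyclotomic interpretation. Let $\omega$ be the Teichm\"uller character. If $p\nmid B_{p-k}$, then the $p$-adic zeta value $L_p(k,\omega^{1-k})$ is a unit, by Kummer's congruences, and the $\omega^k$-eigenspace of the $p$-part of the class group of $\Q(\mu_p)$ is trivial, by Herbrand's theorem \cite[Chapters 5, 6]{Wash}. Thus, outside a set of primes of upper density $O(s\log s/L^2)$, both properties hold for some odd $k\in[s,s+L]$.

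We stress that we do not prove $Z(k)\neq 0$ for all odd $k$, nor for any prescribed $k$.

\subsection{Determinants and congruences}
Modulo a prime $p\in\PP(T,r)$, the first Taylor coefficients of the Bernoulli polynomial $B_{p-h}(t)$ at $t=1,2,3,\ldots$ are the reductions of rational numbers which do not depend on $p$. We place these numbers in a large matrix. Modulo $p$ its rank is small, because its rows come from polynomials of degree about $p$. Over $\Q$ its rank is maximal, because the underlying difference equation has no rational solution. A non-zero maximal minor is therefore divisible by a high power of each prime in $\PP(T,r)$ in a long range, and its size limits the number of such primes.

The obstacle in weight $s$ is the size of the denominators. Removing them costs about $s$ linear conditions at each evaluation point, while an interval of length $L$ provides only about $L$ Taylor coefficients there. We overcome this by writing the weight as a sum $h=a+c$, with $a$ indexing rows and $c$ indexing columns. The same linear conditions then serve for every $c$, and each point provides up to about $L^2$ columns. This is the origin of the square root in corollary \ref{cor:main}.

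Several ingredients have a long history. Determinants were used in irrationality proofs in \cite{Zud17,Fauzan,FLSZ}. Playing their $p$-adic divisibility against their size is the principle of the determinant method of Heath-Brown \cite{HB} and, with many primes at once, of Salberger \cite{Salberger}. Our non-vanishing argument is a difference analogue of Shidlovskii's lemma, in the form with several solutions due to Bertrand and Beukers \cite{BB}. A first order difference equation is used for a similar purpose in \cite[\S5]{FLSZ}. Denominators of divided differences of integer-valued functions go back to de Bruijn \cite{dB}, and a logarithmic saving like that of lemma \ref{lem:denom} is essential in Fischler's work \cite{Fischler}.

\subsection{Plan}
In \S\ref{sect:germs} we compute the Taylor expansions of Bernoulli polynomials modulo $p$. The non-vanishing lemma is proved in \S\ref{sect:nonvan}, and the arithmetic estimates in \S\ref{sect:arith}. In \S\ref{sect:sumsets} we prove a density bound for general sumsets and deduce theorem \ref{thm:interval}. Theorem \ref{thm:AP} requires several variables and is proved in \S\ref{sect:AP}. We end with some comments in \S\ref{sect:comments}.

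\section{Bernoulli polynomials modulo $p$}\label{sect:germs}

\subsection{Expansions at the positive integers}
Fix an integer $K\geq1$. For integers $h\geq2$, $j\geq1$ and a sequence $b=(b_l)$, put
\[\phi_h[b](z)=-\frac1h\sum_{\nu=0}^{K-1}\binom{-h}{\nu}b_{h+\nu}\,z^{\nu}\ ,\qquad S_h(j,z)=\sum_{i=1}^{j-1}\frac{i}{(i+z)^{h+1}}\in\Q[[z]]\ .\]
For a prime $p>h+K$, write $B^{(p)}_l=B_{p-l}$ and
\[E_h(t)=\frac{B_{p-h}(t)}{p-h}\ .\]
This polynomial has degree at most $p-2$, so its coefficients are $p$-integral by the von Staudt--Clausen theorem.

\begin{lem}\label{lem:germ}
If $p>h+K$ and $1\leq j\leq p$, then
\[E_h(j+z)\equiv\phi_h[B^{(p)}](z)+S_h(j,z)\pmod{(p,z^K)}\ .\]
\end{lem}

\begin{proof}
Since $E_h(t+1)-E_h(t)=t^{p-h-1}$, we have
\[E_h(j+z)=\frac1{p-h}\sum_{\nu}\binom{p-h}{\nu}B_{p-h-\nu}z^\nu+\sum_{i=0}^{j-1}(i+z)^{p-h-1}\ .\]
The first sum gives $\phi_h[B^{(p)}]$. In the second, the term $i=0$ is divisible by $z^K$. For $0<i<p$, the series $i+z$ is invertible and $(i+z)^p\equiv i+z^p\equiv i$.
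\end{proof}

\subsection{A model in characteristic zero}
\begin{defn}
Given $r\in\Q^T$, set $r_l=0$ for $l\notin T$ and define
\[F_h(j,z)=\phi_h[r](z)+S_h(j,z)\ \in\ \Q[[z]]\ .\]
\end{defn}

These series do not depend on $p$. Whatever the value of $r$, they satisfy
\begin{equation}\label{diffeq}
F_h(j+1,z)-F_h(j,z)=t^{-h}-z\,t^{-h-1}\qquad\hbox{where } t=j+z\ .
\end{equation}

\section{Difference modules and non-vanishing}\label{sect:nonvan}

\subsection{Stable subspaces}
Let $\kk$ be a field of characteristic zero and let $\sigma$ be the automorphism $t\mapsto t+1$ of $\kk(t)$. Let $V,V'$ be finite-dimensional $\kk$-vector spaces and let $\delta:V\to\kk(t)\otimes V'$ be $\kk$-linear. Extend $\sigma$ semilinearly to
\[\mathcal M=\kk(t)\otimes(V\oplus V')\]
by setting $\sigma v=v+\delta(v)$ for $v\in V$, and $\sigma v'=v'$ for $v'\in V'$.

\begin{lem}\label{lem:stable}
Suppose that no $\delta(v)$ has a pole at a non-zero integer. Let $W$ be a $\sigma$-stable $\kk(t)$-subspace of $\mathcal M$ which is not contained in $\kk(t)\otimes V'$. Then there is a non-zero $v\in V$ such that all coefficients of the polar part of $\delta(v)$ at $t=0$ lie in $W\cap V'$.
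\end{lem}

\begin{proof}
A subspace of $\kk(t)^N$ which is stable under the coordinatewise action of $\sigma$ is spanned by constant vectors, since its reduced echelon basis is fixed by $\sigma$. This applies to the submodule $\kk(t)\otimes V'$ and to the corresponding quotient of $\mathcal M$. It follows that $W\cap(\kk(t)\otimes V')=\kk(t)\otimes W_0$, where $W_0=W\cap V'$, and that $W$ contains an element $v+y$ with $0\neq v\in V$ and $y\in\kk(t)\otimes V'$. Applying $\sigma-1$ gives
\[\delta(v)+\sigma y-y\ \in\ \kk(t)\otimes W_0\ .\]
Let $\lambda$ be a linear form on $V'$ which vanishes on $W_0$, and put $f=\lambda(y)$. Then $\lambda(\delta(v))=f(t)-f(t+1)$. If $f$ had poles in $\Z$, with least element $i_0$ and greatest element $i_1$, then this difference would have poles at both $i_0-1$ and $i_1$. This is excluded by hypothesis. So $\lambda(\delta(v))$ is regular at $0$ for every such $\lambda$, which proves the lemma.
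\end{proof}

\subsection{A zero estimate for sums of weights}
Let $A,C$ be finite non-empty sets of positive integers, with $\alpha=|A|$ and $\gamma=|C|$. Let $M>\max A+\max C$ be an integer. To a family of polynomials $(P_a)_{a\in A}$ in $\Q[t]$ we associate the series
\begin{equation}\label{Psi}
\Psi_c(j,z)=\sum_{a\in A}P_a(j+z)\,F_{a+c}(j,z)\qquad\hbox{for } c\in C,\ j\geq1\ .
\end{equation}

\begin{prop}\label{prop:zero}
Suppose that the $P_a$ have degree $<m$ and are not all zero, and that $\Psi_c(j,z)\equiv0\pmod{z^K}$ for all $c\in C$ and $1\leq j\leq n$. Then, with $\rho_0=\alpha+2\gamma$,
\[\gamma K(n-\rho_0)\leq\rho_0\,(m+\rho_0M)\ .\]
\end{prop}

\begin{proof}
Take $\kk=\Q$. Let $V$ have basis $(e_a)_{a\in A}$, let $V'$ have basis $(u_c,u'_c)_{c\in C}$, and put
\[\delta(e_a)=t^{-a}\,U(t)\ ,\qquad U(t)=\sum_{c\in C}\big(t^{-c}u_c-t^{-c-1}u'_c\big)\ .\]
For $c\in C$ and $j\geq1$ define $\ev_{c,j}:\mathcal M\to\Q((z))$ by
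\[t\mapsto j+z\ ,\qquad e_a\mapsto F_{a+c}(j,z)\ ,\qquad u_c\mapsto1\ ,\qquad u'_c\mapsto z\ ,\]
and by sending $u_{c'},u'_{c'}$ to zero when $c'\neq c$. Equation \eqref{diffeq} says that $\ev_{c,j}\circ\sigma=\ev_{c,j+1}$. The element $\xi=\sum_aP_ae_a$ satisfies $\ev_{c,j}(\xi)=\Psi_c(j,z)$.

Let $W$ be the span of the $\sigma^i\xi$ for $i\geq0$. It has a basis $\xi,\sigma\xi,\ldots,\sigma^{\rho-1}\xi$, where $\rho\leq\rho_0$. Let $v$ be the vector provided by lemma \ref{lem:stable}. Then $\delta(v)$ is a non-zero multiple of $U(t)$, and is equal to its own polar part at $0$. Hence $U(t)\in\Q(t)\otimes(W\cap V')$. Taking the coefficient of $t^{-c}$, we find that
\[y_c=u_c-u'_{c-1}\ \in\ W\qquad\hbox{for all } c\in C\ ,\]
where $u'_{c-1}=0$ if $c-1\notin C$.

Put $q=(t(t+1)\cdots(t+\rho-1))^M$. For $0\leq i<\rho$, the coordinates of $q\,\sigma^i\xi$ are polynomials of degree at most $m+\rho M$. The matrix of these coordinates therefore has a non-zero maximal minor $\Delta\in\Q[t]$, with
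\[\deg\Delta\leq\rho\,(m+\rho M)\ .\]
It suffices to show that $\Delta$ vanishes to order at least $\gamma K$ at each integer $1\leq j\leq n-\rho$.

Let $\mathcal O$ be the local ring of $\Q[t]$ at $j$. The elements of $W$ with coordinates in $\mathcal O$ form a free $\mathcal O$-module of rank $\rho$. The $y_c$ are linearly independent modulo the maximal ideal, so they are the first $\gamma$ members of a basis $w_1,\ldots,w_\rho$ of this module. Write $q\,\sigma^i\xi=\sum_lR_{il}w_l$ with $R_{il}\in\mathcal O$. Then $\det R$ divides $\Delta$ in $\mathcal O$.

The $\rho\times\gamma$ matrix $Y=(\ev_{c,j}(w_l))_{l,c}$ has entries in $\Q[[z]]$, and its top $\gamma\times\gamma$ block is the identity modulo $z$. Thus $Y$ consists of the first $\gamma$ columns of a matrix in $\mathrm{GL}_\rho(\Q[[z]])$. On the other hand, the entries of $R(j+z)\,Y$ are the series $q(j+z)\Psi_c(j+i,z)$, which are divisible by $z^K$. It follows that $z^{\gamma K}$ divides $\det R(j+z)$, as required.
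\end{proof}

\section{Denominators and divisibility}\label{sect:arith}

\subsection{Divided differences}
We write $P[x_0,\ldots,x_e]$ for the divided difference of order $e$ of a polynomial $P$. Nodes may be repeated. If $Q$ is the polynomial part of $P(t)/(t-\tau)^h$, where $h\geq0$, then
\begin{equation}\label{divdiff}
[z^\nu]\,Q(j+z)=P[\,\underbrace{\tau,\ldots,\tau}_{h},\underbrace{j,\ldots,j}_{\nu+1}\,]\ .
\end{equation}

\begin{lem}\label{lem:denom}
Let $R\geq2$ and $m\geq R^2$ be integers. There is a positive integer $D(m,R)$, with
\[\log D(m,R)\ll m\log R\ ,\]
which has the following property. Let $P$ be an integer-valued polynomial of degree $\leq m$, let $0\leq e\leq R$, and let $x_0,\ldots,x_e$ be integers in $[0,m]$. Then
\[D(m,R)\,P[x_0,\ldots,x_e]\in\Z\qquad\hbox{and}\qquad |P[x_0,\ldots,x_e]|\leq2\max_{|t|=2m}|P(t)|\ .\]
\end{lem}

\begin{proof}
For an integer $y$, the polynomial $P$ is a $\Z$-linear combination of the $\binom{t-y}{i}$ with $i\leq m$, and
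\[\frac1{t-y}\binom{t-y}{i}=\frac1i\binom{t-y-1}{i-1}\qquad\hbox{for } i\geq1\ .\]
So $\mathrm{lcm}(1,\ldots,m)\,P[y,t]$ is integer-valued. By induction, $\mathrm{lcm}(1,\ldots,m)^R$ clears the denominator of $P[x_0,\ldots,x_e]$. So does $m!$, because $m!\,P\in\Z[t]$. Let $D(m,R)$ be the greatest common divisor of these two integers. The estimates of Chebyshev and Mertens give
\[\log D(m,R)\leq\pi(m/R)\,R\log m+\sum_{m/R<p\leq m}\frac{m\log p}{p-1}\ll m\log R\ ,\]
where we used $m/R\geq\sqrt m$. The last assertion follows from Cauchy's formula for divided differences on the circle $|t|=2m$.
\end{proof}

\subsection{A criterion}
\begin{prop}\label{prop:crit}
Let $G$ be a matrix with $N$ rows and rank $N$, whose entries are integers of a number field $F$. Suppose that all conjugates of all entries have absolute value at most $e^\kappa$. Let $\mathcal Q$ be a set of primes, unramified in $F$, such that $G$ has rank at most $3N/4$ modulo every prime ideal above a member of $\mathcal Q$. Then
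\[\sum_{p\in\mathcal Q}\log p\leq4\kappa+2\log N\ .\]
\end{prop}

\begin{proof}
Let $\Delta$ be a non-zero $N\times N$ minor of $G$. If $\mathfrak p$ lies above $p\in\mathcal Q$, the corresponding submatrix has corank at least $N/4$ modulo $\mathfrak p$, and so $v_{\mathfrak p}(\Delta)\geq N/4$. Taking the norm of $\Delta$ and applying Hadamard's inequality gives $\frac N4\sum_{p\in\mathcal Q}\log p\leq N\kappa+\frac N2\log N$.
\end{proof}

\section{Sumsets and short intervals}\label{sect:sumsets}

\begin{thm}\label{thm:sumset}
Let $A,C$ be finite non-empty sets of positive integers and let $K\geq1$ be an integer. Put
\[T=A+C+\{0,\ldots,K-1\}\ ,\qquad M=1+\max T\ ,\]
and suppose that $K|C|\geq8M$. Then for every $r\in\Q^T$ and all sufficiently large $x$,
\[\theta(\PP(T,r),x)\ll\frac{|C|}{|A|}\,x\log M\ .\]
If $r=0$, this holds for all $x\geq4M^3$.
\end{thm}

The proof occupies \S\S\ref{subsect:param}--\ref{subsect:end}.

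\subsection{Parameters}\label{subsect:param}
Write $\alpha=|A|$ and $\gamma=|C|$, and note that $\alpha<M$ and $M\geq3$. We may assume that $\gamma\leq\alpha/4$, since the bound is trivial otherwise. For $x\geq4M^3$ set
\[n=\lceil\gamma x/M\rceil\ ,\qquad m=\lceil4Mn/\alpha\rceil\ ,\qquad N=\alpha m\ .\]
Then $n\geq4M^2$, $m\geq4n$ and $m\ll\gamma x/\alpha$. Moreover
\begin{equation}\label{quarters}
\gamma x\leq Mn\leq N/4\qquad\hbox{and}\qquad\gamma m\leq N/4\ .
\end{equation}
Let $\mathcal V$ be the $\Z$-module of families $(P_a)_{a\in A}$ of integer-valued polynomials of degree $<m$. It has rank $N$. As a basis we take the families with a single non-zero member, equal to $\binom t\mu$ for some $0\leq\mu<m$.

\subsection{The matrix}
For $(P_a)\in\mathcal V$, $c\in C$ and $1\leq\tau\leq n$, consider the rational function
\[\Phi_{c,\tau}(t)=\sum_{a\in A}\frac{P_a(t)}{(t-\tau)^{a+c+1}}\ .\]
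Substituting $i=j-\tau$ in the definition of $S_h$, we can rewrite \eqref{Psi} as
\begin{equation}\label{Psi2}
\Psi_c(j,z)=\sum_{a\in A}P_a(j+z)\,\phi_{a+c}[r](z)+\sum_{\tau=1}^{j-1}(j-\tau)\,\Phi_{c,\tau}(j+z)\ .
\end{equation}
Let $\Psi^\flat_c(j,z)$ be the same expression with each $\Phi_{c,\tau}$ replaced by its polynomial part. Put $c_0=\max C$, and consider the following linear forms on $\mathcal V$.
\begin{enumerate}
\item[(I)] The coefficient of $(t-\tau)^{-e}$ in $\Phi_{c_0,\tau}$, for $1\leq\tau\leq n$ and $1\leq e\leq M$.
\item[(II)] The coefficient $[z^\nu]\Psi^\flat_c(j,z)$, for $c\in C$, $1\leq j\leq n$ and $0\leq\nu<K$.
\item[(III)] The coefficient $[z^\nu]\Psi_c(j,z)$, for the same $c,j,\nu$.
\end{enumerate}
Let $G_0$ be the matrix whose rows are indexed by the basis of $\mathcal V$, and whose columns are the forms (I) and (II).

\begin{lem}\label{lem:span}
Each form \textup{(III)} differs from the corresponding form \textup{(II)} by a linear combination of the forms \textup{(I)} with coefficients in $\Z[1/n!]$.
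\end{lem}

\begin{proof}
The pole of $\Phi_{c_0,\tau}$ has order at most $M$, and $\Phi_{c,\tau}=(t-\tau)^{c_0-c}\Phi_{c_0,\tau}$. So for every $c$, each coefficient of the polar part of $\Phi_{c,\tau}$ is either zero or one of the forms (I). In \eqref{Psi2} these coefficients are multiplied by the series $(j-\tau)(j-\tau+z)^{-e}$, which lie in $\Z[1/n!][[z]]$.
\end{proof}

\subsection{The rank over $\Q$ and modulo $p$}
\begin{lem}\label{lem:ranks}
The matrix $G_0$ has rank $N$. If $p\in\PP(T,r)$ and $m<p\leq x$, then $G_0$ is $p$-integral and its rank modulo $p$ is at most $3N/4$.
\end{lem}

\begin{proof}
Suppose that a non-zero element of $\mathcal V$ is annihilated by the forms (I) and (II). By lemma \ref{lem:span} it is annihilated by the forms (III), so proposition \ref{prop:zero} applies. We have $\rho_0\leq\frac32\alpha<\frac32M$, and hence $\rho_0m\leq6Mn+\frac32M$. Since $\gamma K\geq8M$, we obtain
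\[8M\big(n-\tfrac32M\big)\leq6Mn+\tfrac32M+\tfrac94M^3\ .\]
This says that $2n\leq\frac94M^2+12M+\frac32$, which is false for $n\geq4M^2$ and $M\geq3$. So the rank is $N$.

Now let $p$ be as in the statement. Since $p>m>\max(n,M)$, the polynomials $P_a$ and all the forms above are $p$-integral. By lemma \ref{lem:span}, we may compute the rank modulo $p$ using (I) and (III). There are $Mn$ forms of type (I).

Fix $c\in C$. Every index $a+c+\nu$ lies in $T$, so lemma \ref{lem:germ} gives
\[\Psi_c(j,z)\equiv\Big(\sum_{a\in A}P_aE_{a+c}\Big)(j+z)\pmod{(p,z^K)}\ .\]
The polynomial in brackets does not depend on $j$, and has degree $<p+m$. Hence the forms (III) with this value of $c$ span a space of dimension at most $p+m$ modulo $p$. The total rank is at most $Mn+\gamma(p+m)$, which is at most $3N/4$ by \eqref{quarters}.
\end{proof}

\subsection{Proof of theorem \ref{thm:sumset}}\label{subsect:end}
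By \eqref{divdiff}, each entry of $G_0$ is a linear combination of divided differences of order at most $M$ of some $\binom t\mu$, at nodes in $[1,n]$. The coefficients of this combination are integers of total size at most $n^2$, together with coefficients of one of the polynomials $\phi_{a+c}[r]$. Let $d_r$ be a common denominator of the latter, with $d_0=1$.

On the circle $|t|=2m$ we have $|\binom t\mu|\leq8^m$. By lemma \ref{lem:denom}, the matrix $G=d_rD(m,M)\,G_0$ has integer entries of absolute value at most $e^\kappa$, where
\[\kappa\ll m\log M+O_r(1)\ .\]
The last term does not depend on $x$, and is absent when $r=0$.

Apply proposition \ref{prop:crit} to $G$, using lemma \ref{lem:ranks}. The primes $p\leq m$ contribute $O(m)$ to $\theta$, and $\log N\ll m$. Therefore
\[\theta(\PP(T,r),x)\ll m\log M+O_r(1)\ll\frac\gamma\alpha\,x\log M+O_r(1)\ .\]
This proves the theorem. \qed

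\subsection{Proof of theorem \ref{thm:interval}}
We may assume that $L\geq3$. Put $K=\lfloor L/3\rfloor$ and $\gamma=\lceil16s/K\rceil$. If $\gamma>K$ then $s/L^2\gg1$ and there is nothing to prove. Otherwise take
\[A=\{s-1,\ldots,s+K-2\}\qquad\hbox{and}\qquad C=\{1,\ldots,\gamma\}\ .\]
The set $T'=A+C+\{0,\ldots,K-1\}$ is contained in $[s,s+L-3]$. Thus $M\leq2s$ and $K\gamma\geq8M$.

Define $r'\in\Q^{T'}$ by $r'_l=r_l$ for odd $l$ and $r'_l=0$ for even $l$. Since Bernoulli numbers of odd index $\geq3$ vanish, we have $\PP(T,r)\subset\PP(T',r')$. Finally $|C|/|A|\ll s/L^2$ and $4M^3\leq32s^3$, so theorem \ref{thm:sumset} gives both assertions. \qed

\section{Arithmetic progressions}\label{sect:AP}

To isolate a progression in a power series, one averages over the rotations of $z$ by roots of unity. These rotations do not preserve the set of evaluation points $\Z$. We therefore replace $\Z$ by a lattice of rank $d=\varphi(g)$, and take Taylor expansions along a single irrational direction. In this section implied constants may depend on $g$.

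\subsection{Set-up}
Let $\eta=e^{2\pi i/g}$ and $\beta=(1,\eta,\ldots,\eta^{d-1})$. For $0\leq a<g/2$ write $\eta^a=\sum_{i=0}^{d-1}b_{ai}\eta^i$ with $b_{ai}\in\Z$, and put $b=1+\max_a\sum_i|b_{ai}|$. Given a large integer $n$, define affine functions of $\mathbf t=(t_0,\ldots,t_{d-1})$ by
\[\ell_a(\mathbf t)=bn+\sum_ib_{ai}t_i\ .\]
For $\mathbf j$ in the grid $\Gamma_n=\{0,\ldots,n\}^d$ we have
\[n\leq\ell_a(\mathbf j)<2bn\qquad\hbox{and}\qquad\ell_a(\mathbf j+z\beta)=\ell_a(\mathbf j)+\eta^az\ .\]
Let $H,K\geq1$ be integers. For $s\leq h<s+H$ and $\mathbf j\in\Gamma_n$, put
\[\widetilde E_h(\mathbf t)=\sum_{0\leq a<g/2}\eta^{a(h-k_0)}E_h(\ell_a(\mathbf t))\ ,\qquad \widetilde F_h(\mathbf j,z)=\sum_{0\leq a<g/2}\eta^{a(h-k_0)}F_h(\ell_a(\mathbf j),\eta^az)\ .\]

\begin{lem}\label{lem:germAP}
Let $T$ be as in theorem \ref{thm:AP} and suppose that $s+H+K\leq s^{d+1}$. If $p\in\PP(T,r)$ and $p>\max(2bn,s^{d+1}+2)$, then
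\[\widetilde E_h(\mathbf j+z\beta)\equiv\widetilde F_h(\mathbf j,z)\pmod{(p,z^K)}\ .\]
\end{lem}

\begin{proof}
Put $l=h+\nu$. By lemma \ref{lem:germ}, the coefficient of $z^\nu$ in the difference of the two sides is congruent to a $p$-integral multiple of
\[(B_{p-l}-r_l)\sum_{0\leq a<g/2}\eta^{a(l-k_0)}\ .\]
If $l$ is even then $B_{p-l}=r_l=0$. If $l\in T$ then the first factor vanishes modulo $p$. In the remaining case $\eta^{l-k_0}$ is a non-trivial root of unity of order dividing $g/2$, and the sum vanishes.
\end{proof}

\subsection{A zero estimate}
We use Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Phil}, in the case of the group $\mathbb G_a^d$ and a single derivation.

\begin{thm}[Philippon]\label{thm:phil}
Let $\Sigma\subset\C^d$ be a finite set containing $0$, let $0\neq\beta\in\C^d$, and let $K_0\geq0$ and $D\geq1$ be integers. Suppose that a non-zero polynomial of degree $\leq D$ vanishes to order at least $dK_0+1$ in the direction $\beta$ at every sum of $d$ elements of $\Sigma$. Then there is a linear subspace $U\subset\C^d$ of codimension $e\geq1$ such that
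\[(K_0+1)^\varepsilon\ |(\Sigma+U)/U|\ll_dD^{e}\ ,\]
where $\varepsilon=0$ if $\beta\in U$, and $\varepsilon=1$ otherwise.
\end{thm}

\begin{prop}\label{prop:zeroAP}
There is a constant $c_g$ with the following property. Fix integers $s\geq2$ and $H,K,\lambda\geq1$ with $K>c_g(\lambda H)^d$, and let $n$ be sufficiently large. If $P_h\in\Q(\eta)[\mathbf t]$ have degree $\leq\lambda n$ and
\[\sum_{s\leq h<s+H}P_h(\mathbf j+z\beta)\,\widetilde F_h(\mathbf j,z)\equiv0\pmod{z^K}\qquad\hbox{for all }\mathbf j\in\Gamma_n\ ,\]
then all the $P_h$ are zero.
\end{prop}

\begin{proof}
Let $\kk=\Q(\eta)(t_1,\ldots,t_{d-1})$ and $t=\ell_0=t_0+bn$. Then $\sigma$ is translation by $\mathbf e=(1,0,\ldots,0)$. By \eqref{diffeq},
\[\widetilde F_h(\mathbf j+\mathbf e,z)-\widetilde F_h(\mathbf j,z)=f_h(\mathbf j+z\beta)+z\,f^*_h(\mathbf j+z\beta)\ ,\]
where $f_h$ and $f^*_h$ are linear combinations, with constant coefficients, of the functions $(\ell_a+i)^{-h}$ and $(\ell_a+i)^{-h-1}$ with $|i|<b$. The index $a=0$ contributes $t^{-h}$ to $f_h$ and $-t^{-h-1}$ to $f_h^*$. If $0<a<g/2$, then $\eta^a\notin\Q$, so $\ell_a$ involves one of $t_1,\ldots,t_{d-1}$. The corresponding terms, viewed in $\kk(t)$, have no pole in $\Z$.

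Let $V$ have basis $(e_h)$, let $V'$ have basis $u,u'$, and put $\delta(e_h)=f_hu+f^*_hu'$. Suppose that $\xi=\sum_hP_he_h$ is non-zero. Let $W$ be the span of the $\sigma^i\xi$, of dimension $\rho\leq H+2$. For $0\neq v\in V$, the polar part of $\delta(v)$ at $0$ is a non-zero multiple of $u-t^{-1}u'$. Lemma \ref{lem:stable} therefore shows that $u\in W$.

Let $q=\prod_a\prod_{|i|\leq b\rho}(\ell_a+i)^{s+H}$. Its degree is bounded independently of $n$, and for large $n$ it has no zero on $\Gamma_n$. The vectors $q\,\sigma^i\xi$, for $0\leq i<\rho$, form a basis of $W$, and their coordinates are polynomials of degree at most $2\lambda n$. By Cramer's rule,
\[\Delta\,u=\sum_{i<\rho}\Delta_i\,q\,\sigma^i\xi\]
for polynomials $\Delta,\Delta_i\in\Q(\eta)[\mathbf t]$, where $\Delta\neq0$ and $\deg\Delta\leq6\lambda Hn$.

For $\mathbf j\in\Gamma_{n-\rho}$, substitute $\mathbf t\mapsto\mathbf j+z\beta$, $e_h\mapsto\widetilde F_h(\mathbf j,z)$, $u\mapsto1$ and $u'\mapsto z$. The value of $\sigma^i\xi$ at $\mathbf j$ is the value of $\xi$ at $\mathbf j+i\mathbf e$, which is divisible by $z^K$. Hence $z^K$ divides $\Delta(\mathbf j+z\beta)$.

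Apply theorem \ref{thm:phil} to $\Delta$ with $K_0=\lfloor(K-1)/d\rfloor$ and $\Sigma=\Gamma_{n'}$, where $n'=\lfloor(n-\rho)/d\rfloor$. Let $e'\geq e$ be the codimension of $U\cap\Q^d$ in $\Q^d$. The points of $\Sigma$ in a complementary coordinate subspace are distinct modulo $U$, so
\[(K_0+1)^\varepsilon\,n^{e'}\ll(\lambda Hn)^e\ .\]
The coordinates of $\beta$ are linearly independent over $\Q$. So if $\beta\in U$, then $U$ is not defined over $\Q$ and $e'>e$, which is impossible for large $n$. Thus $\varepsilon=1$ and $K\ll(\lambda H)^d$. This is a contradiction if $c_g$ is large enough.
\end{proof}

\subsection{Proof of theorem \ref{thm:AP}}
Put $c_1=gb+d$ and
\[H=\lceil s^{1/(2d)}\rceil\ ,\qquad S=s+H\ ,\qquad K=\lfloor c_g(c_1SH)^d\rfloor+1\ .\]
Then $K\ll s^{d+1/2}$. For large $s$ we therefore have $S+K\leq s^{d+1}$, and also $c_1\leq H^{1/d}/4$. Fix such an $s$, let $x$ tend to infinity, and set
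\[n=\Big\lceil\frac{4x}{H^{1/d}S}\Big\rceil\ ,\qquad m=Sn\ ,\qquad N=Hm^d\ .\]
For $\boldsymbol\mu\in\{0,\ldots,m-1\}^d$ define
\[P_{\boldsymbol\mu}(\mathbf t)=\prod_{i=0}^{d-1}\binom{t_i}{\mu_i}\prod_{0\leq a<g/2}\Pi(\ell_a(\mathbf t))\ ,\qquad\hbox{where}\quad\Pi(t)=\binom{t-1}{2bn}^{S}\ .\]
These polynomials are linearly independent and have degree at most $c_1m$. Let $G_0$ be the matrix with entries
\[[z^\nu]\ P_{\boldsymbol\mu}(\mathbf j+z\beta)\,\widetilde F_h(\mathbf j,z)\ ,\]
whose $N$ rows are indexed by $(h,\boldsymbol\mu)$, and whose columns are indexed by $\mathbf j\in\Gamma_n$ and $0\leq\nu<K$. By proposition \ref{prop:zeroAP}, with $\lambda=c_1S$, it has rank $N$.

We next bound its entries. Writing $\mathbf t=\mathbf j+z\beta$, the terms of $S_h(\ell_a(\mathbf j),\eta^az)$ have the form $i\,(\ell_a(\mathbf t)-\tau)^{-h-1}$ with $1\leq i,\tau<2bn$. Since $h+1\leq S$, the polynomial $\Pi(t)$ is divisible by $(t-\tau)^{h+1}$. By \eqref{divdiff} and Leibniz' rule, each entry is therefore a linear combination of products of $d+g/2$ divided differences. These have order at most $S+K$ and nodes in $[0,2bn]$, and are taken of the polynomials $\binom t{\mu_i}$ and $\Pi$. The coefficients of the combination lie in $\Q(\eta)$ and have a common denominator independent of $n$. In every embedding, the sum of their absolute values is $O_{s,r}(n^2)$.

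The polynomials $\binom t{\mu_i}$ and $\Pi$ are integer-valued, have degree at most $2bm$, and are bounded by $e^{O(m\log s)}$ on the circle $|t|=4bm$. Apply lemma \ref{lem:denom} with $(2bm,S+K)$ in place of $(m,R)$. For large $x$, it provides a non-zero integer multiple $G$ of $G_0$ with entries in $\Z[\eta]$, all of whose conjugates are bounded by $e^\kappa$ with $\kappa\ll m\log s$.

Finally, let $p\in\PP(T,r)$ with $2bm<p\leq x$, and let $\mathfrak p$ be a prime of $\Z[\eta]$ above $p$. By lemma \ref{lem:germAP}, the row $(h,\boldsymbol\mu)$ of $G_0$ is congruent modulo $\mathfrak p$ to the vector of Taylor coefficients of $P_{\boldsymbol\mu}\widetilde E_h$ along $\beta$ at the points of $\Gamma_n$. This polynomial in $d$ variables has degree $<p+c_1m\leq H^{1/d}m/2$. So the rank of $G$ modulo $\mathfrak p$ is at most $(H^{1/d}m/2)^d\leq N/2$. Proposition \ref{prop:crit} now gives
\[\theta(\PP(T,r),x)\ll m\log s\ll H^{-1/d}\,x\log s\]
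for all large $x$, and the theorem follows. \qed

\section{Comments}\label{sect:comments}

\subsection{Dense sumsets}
Theorem \ref{thm:sumset} also applies to sets which contain no long interval. Fix $\epsilon>0$, let $X$ be large, and let $A,C\subset[1,X]$ each have at least $\epsilon X$ elements. Replace $C$ by a subset whose size is a small constant times $\epsilon X/\log X$, and take $K=\lceil24X/|C|\rceil$. Then $M\leq3X$, and the density bound is less than $1$. Hence some odd $k$ with $Z(k)\notin\Q$ lies within $O(\epsilon^{-1}\log X)$ of $A+C$.

\subsection{Limits of the method}
In \S\ref{sect:sumsets}, the number of rows $\alpha m$ must exceed the number $Mn$ of forms of type (I). For an interval of length $L$ this forces $m\gg sn/L$. On the other hand, the rank modulo $p$ drops only when $p\ll Kn\leq Ln$. The two estimates meet when $L$ is about $\sqrt s$. To treat substantially shorter intervals, and in particular a single weight, one would need a cheaper way to remove the denominators of the sums $S_h(j,z)$.

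\begin{thebibliography}{FLSZ26}

\bibitem[BB85]{BB} D. Bertrand and F. Beukers. \'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es. {\em Ann. Sci. \'Ecole Norm. Sup.}, 18:181--192, 1985.

\bibitem[BR01]{BR} K. Ball and T. Rivoal. Irrationalit\'e d'une infinit\'e de valeurs de la fonction z\^eta aux entiers impairs. {\em Invent. Math.}, 146:193--207, 2001.

\bibitem[dB55]{dB} N. G. de Bruijn. Some classes of integer-valued functions. {\em Indag. Math.}, 17:363--367, 1955.

\bibitem[Fau26]{Fauzan} A. Fauzan. $\zeta(5)$ is irrational. Preprint, Zenodo, doi:10.5281/zenodo.22826419, 2026.

\bibitem[Fis21]{Fischler} S. Fischler. Linear independence of odd zeta values using Siegel's lemma. arXiv:2109.10136, 2021.

\bibitem[FLSZ26]{FLSZ} S. Fischler, L. Lai, J. Sprang and W. Zudilin. Many more odd zeta values are irrational. arXiv:2611.16156, 2026.

\bibitem[HB02]{HB} D. R. Heath-Brown. The density of rational points on curves and surfaces. {\em Ann. of Math.}, 155:553--595, 2002.

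\bibitem[Hof15]{Hoffman} M. E. Hoffman. Quasi-symmetric functions and mod $p$ multiple harmonic sums. {\em Kyushu J. Math.}, 69:345--366, 2015.

\bibitem[Kan19]{Kaneko} M. Kaneko. An introduction to classical and finite multiple zeta values. {\em Publ. Math. Besan\c con}, no. 1, 103--129, 2019.

\bibitem[Ope26]{OpenAI} OpenAI. Algebraic independence of odd zeta values. Preprint, December 11, 2026.

\bibitem[Phi86]{Phil} P. Philippon. Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs. {\em Bull. Soc. Math. France}, 114:355--383, 1986.

\bibitem[Sal23]{Salberger} P. Salberger. Counting rational points on projective varieties. {\em Proc. London Math. Soc.}, 126:1092--1133, 2023.

\bibitem[Sek24]{Seki} S. Seki. Regular primes, non-Wieferich primes, and finite multiple zeta values of level $N$. {\em Integers}, 24, 2024.

\bibitem[Was97]{Wash} L. C. Washington. {\em Introduction to cyclotomic fields}. Second edition, Springer, 1997.

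\bibitem[Zha08]{Zhao} J. Zhao. Wolstenholme type theorem for multiple harmonic sums. {\em Int. J. Number Theory}, 4:73--106, 2008.

\bibitem[Zud02]{Zud02} W. Zudilin. Irrationality of values of the Riemann zeta function. {\em Izv. Math.}, 66:489--542, 2002.

\bibitem[Zud17]{Zud17} W. Zudilin. A determinantal approach to irrationality. {\em Constr. Approx.}, 45:301--310, 2017.

\end{thebibliography}

\end{document}
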